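\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introA}{Theorem~\ref{thm:main}}
\newtheorem*{introB}{Corollary~\ref{cor:complexes}}
\newtheorem*{introC}{Corollary~\ref{cor:properties}}
\newtheorem*{introD}{Theorem~\ref{thm:relative}}
\newtheorem*{introE}{Theorem~\ref{thm:hierarchy}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bw}{\mathbf{w}}
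\newcommand{\bt}{b_1^{(2)}}
\newcommand{\ser}[1]{\Q(\!(#1)\!)}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Hierarchies of locally indicable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely generated locally indicable group is hyperbolic, locally quasi-convex and virtually special if and only if all of its non-cyclic finitely generated subgroups have positive first $L^2$-Betti number. Neither a finite presentation nor a bound on dimension is assumed. This extends Linton's theorem on one-relator groups with negative immersions, and it applies to every finite two-complex with negative immersions. With no hypothesis on Betti numbers, we show that every finitely generated locally indicable group is hyperbolic relative to finitely many finitely generated subgroups with vanishing first $L^2$-Betti number. The main tool is a substitute for the Magnus--Moldavanskii hierarchy, built from cocycles with values in the Linnell division ring.
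\end{abstract}

\maketitle

\section{Introduction}

Say that a two-complex $X$ has \emph{negative immersions} if, whenever a finite connected complex $Y$ immerses in $X$, either $\chi(Y)<0$ or $\pi_1(Y)$ is free. This is implied by the definition of Louder and Wilton \cite{LW22}. A uniform version of the condition goes back to Wise, who conjectured that it forces hyperbolicity \cite[Conjecture 14.2]{Wis04}. For a single two-cell, Linton proved more: one-relator groups with negative immersions are hyperbolic and virtually special \cite[Theorem 7.2]{Lin22}. Here and below, virtually special means virtually compact special.

The one-relator theory has since been taken much further. One-relator groups without Baumslag--Solitar subgroups are hyperbolic \cite{OAIa}, and hyperbolic one-relator groups are virtually special \cite{OAIb}. Kharlampovich and Miasnikov have determined the universal relatively hyperbolic structure of a torsion-free one-relator group \cite{KM26}. Like Linton's theorem, these results rest on the Magnus splittings supplied by a one-relator presentation. In another direction, finitely generated parafree groups have been shown to be hyperbolic and linear \cite{Pro26}.

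In this article we remove the presentation altogether. We keep only two consequences of negative immersions: local indicability, and positivity of the first $L^2$-Betti numbers of subgroups.

\begin{introA}
Let $G$ be a finitely generated locally indicable group. The following are equivalent:
\begin{enumerate}
\item $\bt(H)>0$ for every non-cyclic finitely generated subgroup $H\leqslant G$.
\item $G$ is hyperbolic, locally quasi-convex and virtually special.
\end{enumerate}
\end{introA}

Linton's theorem is the one-relator case of the next corollary, in which no uniformity is required.

\begin{introB}
The fundamental group of a finite connected two-complex with negative immersions is hyperbolic, locally quasi-convex and virtually special.
\end{introB}

Finite presentability and two-dimensionality are part of the output of the theorem.

\begin{introC}
A group satisfying the conditions of Theorem \ref{thm:main} is coherent, linear over $\Z$, virtually free-by-cyclic and of cohomological dimension at most two.
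\end{introC}

\subsection{Relative hyperbolicity}

The hyperbolicity in Theorem \ref{thm:main} is a special case of a statement about all locally indicable groups.

\begin{introD}
Let $G$ be a finitely generated locally indicable group. The maximal non-cyclic subgroups of $G$ with vanishing first $L^2$-Betti number are finitely generated and fall into finitely many conjugacy classes, and $G$ is hyperbolic relative to them.
\end{introD}

We obtain no information about the peripheral subgroups themselves. In particular, we neither use nor recover the theorems of \cite{OAIa,OAIb}, whose essential case is that of vanishing first $L^2$-Betti number.

\subsection{Admissible hierarchies}

The group algebra $\Q G$ embeds in a division ring $\D$ which computes $L^2$-Betti numbers \cite{JL20}. Call $Q\leqslant G$ \emph{null} if $H_1(Q;\D)\to H_1(G;\D)$ is zero. An action on a bipartite tree is \emph{admissible} if one of the two classes of vertices embeds equivariantly in an affine space over $\D$, and every non-cyclic finitely generated null subgroup fixes a vertex in that class. Such actions are acylindrical.

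\begin{introE}
Let $G$ be a finitely generated locally indicable group and let $\CC$ be a class of finitely generated subgroups of $G$. Suppose that $\CC$ contains a finitely generated subgroup $H$ whenever
\begin{enumerate}
\item $H$ is null, or
\item a finite index subgroup of $H$ lies in $\CC$, or
\item $H$ has an admissible tree all of whose finitely generated elliptic subgroups lie in $\CC$.
\end{enumerate}
Then $\CC$ contains every finitely generated subgroup of $G$.
\end{introE}

The Magnus hierarchy terminates because the relator becomes shorter. Ours terminates because the rational expressions for the values of a cocycle $G\to\D$ become simpler.

Several ingredients are borrowed. Induction on the complexity of rational expressions comes from work of Hughes, Dubrovin and Dicks--Herbera--S\'anchez; see \cite{DHS04,Gra20,JL20}. Kielak \cite{Kie20} showed that expanding elements of $\D$ along a chain of subgroups has group-theoretic consequences. The malnormality of kernels of $L^2$-cocycles was exploited by Peterson and Thom \cite{PT11}. Lemma \ref{lem:affine} adapts the tensor square argument of Jaikin-Zapirain \cite{Jai24}, whose $L^2$-closed subgroups are related to splittings in \cite{JKS26}. The homological properties of $\D$ as a $\Q G$-module were studied by Jaikin-Zapirain and Linton \cite{JL25}. We also use HNN approximations as in \cite{BS78}, and a minimality argument modelled on towers \cite{How81}. The overall plan, to construct an acylindrical hierarchy and apply Wise's theorem \cite{Wis21}, is that of \cite{Lin22}.

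\subsection{Outline of the article}

Section \ref{sec:ring} contains what we need about $\D$. Section \ref{sec:trees} produces admissible trees from cocycles. In Section \ref{sec:hierarchy} we prove Theorem \ref{thm:hierarchy}. In Section \ref{sec:finite} we use it to show that admissible splittings may be taken to have finitely generated vertex and edge groups, and in Section \ref{sec:combination} we use it again to establish relative hyperbolicity. The main results are deduced in Section \ref{sec:main}.

\section{The Linnell division ring}\label{sec:ring}

Until the end of Section \ref{sec:combination}, $G$ is a finitely generated locally indicable group and $H$ denotes a subgroup of $G$. An $H$-module is a left $\Q H$-module. Unadorned tensor products are over $\Q$, with the diagonal action.

Let $\D_H$ be the division closure of $\Q H$ in the algebra of operators affiliated to $H$, and put $\D=\D_G$. By \cite{JL20}, $\D$ is a division ring, and $\D_H$ is the division subring generated by $H$. We use the following standard facts; see \cite{JL20,Gra20}.
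\begin{enumerate}
\item[(D1)] The sums $\sum_{gH}g\D_H$ and $\sum_{Hg}\D_Hg$ are direct. If $H_0\leqslant H$ has finite index, then $\D_H=\bigoplus_{H_0h}\D_{H_0}h$. The map $h\mapsto h^{-1}$ extends to an anti-automorphism of $\D_H$.
\item[(D2)] Let $\phi\colon H\to\Z$ have kernel $N$, and let $\phi(t)=1$. Then $\D_H$ is the Ore division ring of the skew Laurent ring $\D_N[t^{\pm1}]$, and so it embeds in $\D_N(\!(t)\!)$. We write $x^{(n)}\in\D_Nt^n$ for the \emph{component} of degree $n$ of $x\in\D_H$.
\item[(D3)] We have $\bt(H)=\dim_{\D}H_1(H;\D)$, where $H_1(H;\D)=\Tor_1^{\Q H}(\D,\Q)$.
\end{enumerate}
A \emph{$\D_H$-space} is a left vector space over $\D_H$. Any $H$-linear map between $\D_H$-spaces is $\D_H$-linear, since the scalars commuting with it form a division subring. If $W$ is a $\D_H$-space and $K\leqslant H$, then
\begin{equation}\label{eq:uct}
H^1(K;W)=\Hom_{\D_H}(H_1(K;\D_H),W).
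\end{equation}

\subsection{Series}

We fix a Conradian left order of maximal rank on $G$ \cite[Section 2]{Gra20}. Thus each non-trivial finitely generated $V\leqslant G$ has an epimorphism $\phi_V\colon V\to\Z$ such that $\phi_V(g)<\phi_V(h)$ implies $g<h$. For $\Omega\subset G$, let $\ser{\Omega}$ be the space of functions $G\to\Q$ whose support is a well-ordered subset of $\Omega$. The main theorem of Gr\"ater \cite{Gra20} gives the following.
\begin{enumerate}
\item[(D4)] The left action of $\Q G$ on $\ser{G}$ extends to an action of $\D$.
\end{enumerate}
We identify $x\in\D$ with the series $x\cdot1$. If $\Omega$ is a union of cosets $Hg$, then the restriction map $z\mapsto z|_\Omega$ is $H$-linear, and hence $\D_H$-linear. In particular, $\ser{H}$ is a $\D_H$-space containing $\D_H$.

If $N=\ker\phi_V$, then $\ser{V}$ consists of the sums $\sum_{n\geqslant n_0}z_n$ with $z_n\in\ser{t^nN}$. So the action of $\D_V$ on it extends to $\D_N(\!(t)\!)$, and
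\begin{equation}\label{eq:level}
x^{(n)}=x|_{\phi_V^{-1}(n)}\qquad\text{for }x\in\D_V.
\end{equation}

An $H$-module $M$ is \emph{torsion-free} if it embeds in a $\D_H$-space; equivalently, if $M\to\D_H\otimes_{\Q H}M$ is injective. This property is preserved by submodules, direct sums, restriction and, by (D1), induction.

\begin{lemma}\label{lem:tensor}
If $Z$ is a torsion-free $H$-module and $M$ is any $H$-module, then $Z\otimes M$ is torsion-free.
\end{lemma}

\begin{proof}
It suffices to treat $Z=\ser{H}$. For each linear functional $\lambda\colon M\to\Q$, the formula $z\otimes m\mapsto\sum_hz(h)\lambda(h^{-1}m)h$ defines an $H$-linear map $\ser{H}\otimes M\to\ser{H}$. The product of these maps is injective.
\end{proof}

Let $F\to H$ be an epimorphism from a finitely generated free group, with kernel $R$. The kernel of the surjection $H_1(F;\D_H)\to H_1(H;\D_H)$ is spanned by the classes $1\otimes(r-1)$ with $r\in R$. It is finite dimensional, so finitely many $r$ suffice; we call these a \emph{sufficient set of relations}. If $F\to\tilde H\to H$ are epimorphisms and a sufficient set dies in $\tilde H$, then $H_1(\tilde H;\D_H)=H_1(H;\D_H)$. A cocycle on $F$ with values in a torsion-free $H$-module descends to $H$ as soon as it vanishes on a sufficient set.

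\begin{lemma}\label{lem:support}
Let $C,Q\leqslant H$, with $Q$ finitely generated and non-cyclic, and let $p\in\ser{H}$. If $(q-1)p$ is supported on finitely many left cosets of $C$ for each $q\in Q$, then so is $p$.
\end{lemma}

\begin{proof}
Fix a finite symmetric generating set $\Sigma$ of $Q$ and consider the Schreier graph on $H/C$. Let $Z$ be the set of cosets meeting $\supp p$. Let $Z_0$ be the finite set of cosets meeting $\supp((s-1)p)$ for some $s\in\Sigma$. Then $p(sh)=p(h)$ whenever $s\in\Sigma$ and $hC\notin Z_0$. Hence, if $\Omega$ is a component of the subgraph spanned by $Z-Z_0$, every edge leaving $\Omega$ ends in $Z_0$.

Choose $h\in\supp p$ with $hC\in\Omega$, and let $E\subset Q$ consist of the elements read along paths in $\Omega$ starting at $hC$. Then $Eh\subset\supp p$. For $q\neq1$, a sequence $(q^ng)_{n\in\Z}$ is strictly monotone and so is not well-ordered. Therefore $E$ contains no coset $\langle q\rangle x$. If $x,x'\in E$ and $xhC=x'hC$, then $x^{-1}x'$ is read along a loop in $\Omega$, so all of its powers lie in $E$ and $x=x'$. Thus $E\to\Omega$ is a bijection, and only finitely many edges of the Cayley graph of $Q$ leave $E$.

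It follows that $qE\mathbin{\triangle}E$ is finite for every $q\neq1$. Every coset $\langle q\rangle x$ which meets $E$ meets this finite set, so $E$ is covered by finitely many such cosets. As $Q$ is indicable and non-cyclic, it has non-trivial elements $q_1,q_2$ with $\langle q_1\rangle\cap\langle q_2\rangle=1$. Hence $E$ is finite. So $\Omega$ is finite and, since $E\neq Q$, it is adjacent to $Z_0$. There are therefore only finitely many components $\Omega$, and $Z$ is finite.
\end{proof}

\subsection{Complexity}

We give a self-contained version of the complexity of \cite{DHS04}. Define two kinds of formal expression recursively. A \emph{word} is a finite, possibly empty, product of atoms. An \emph{atom} is an expression
\[
\alpha=(\lambda_1g_1w_1+\dots+\lambda_rg_rw_r)^{-1},
\]
where $\lambda_i\in\Q^\times$, $g_i\in G$, $g_1=1$, the $w_i$ are words, and the sum is non-zero in $\D$. A \emph{list} is a finite sequence $\bw=(w_1,\dots,w_r)$ of words. Assign ordinal \emph{weights} by
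\[
|\alpha_1\cdots\alpha_k|=|\alpha_1|\oplus\dots\oplus|\alpha_k|,\qquad\|\bw\|=\omega^{|w_1|}\oplus\dots\oplus\omega^{|w_r|},\qquad|\alpha|=\omega^{\|(w_1,\dots,w_r)\|},
\]
where $\oplus$ is the natural sum. All weights are less than $\varepsilon_0$.

Let $G(w)$, respectively $G(\bw)$, be the subgroup generated by all the $g_i$ which occur at any depth. It is finitely generated, and $w\in\D_{G(w)}$. The group $G$ acts on words by conjugation, preserving weights. Write $\Q[H]\bw=\sum_i\Q H\cdot w_i$. The union of the modules $\Q[H]\bw$ with $G(\bw)\leqslant H$ is a division ring, and so it equals $\D_H$.

\begin{lemma}\label{lem:weight}
Let $G(\bw)\leqslant V$, and let $\phi\colon V\to\Z$ be an epimorphism with kernel $N$ which is non-zero on $G(\bw)$. Then any finite set of components of members of $\bw$ lies in $\Q[V]\bw'$ for some list $\bw'$ with $G(\bw')\leqslant N$ and $\|\bw'\|<\|\bw\|$.
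\end{lemma}

\begin{proof}
A word $w$ with $G(w)\leqslant N$ is its own only component, and we keep it in the list. A finite natural sum of ordinals less than $\omega^\beta$ is less than $\omega^\beta$. So it suffices to prove the following claim: if $G(w)\not\leqslant N$, then every component of $w$ is a $\Q V$-combination of words $w'$ with $G(w')\leqslant N$ and $|w'|<|w|$.

We use induction on the construction of $w$. A component of a product is a finite sum of products of components, and natural sums are strictly monotone. So we may assume that $w$ is an atom $s^{-1}$, where $s=\sum\lambda_ig_iw_i$. Put $\sigma=\|(w_1,\dots,w_r)\|$. By induction, $s^{(n)}=\sum\lambda'_jg'_jw'_j$, where $\phi(g'_j)=n$, $G(w'_j)\leqslant N$ and the list $(w'_j)$ has weight at most $\sigma$. Equality would require $G(w_i)\leqslant N$ and $\phi(g_i)=n$ for all $i$. As $g_1=1$, this would give $G(w)\leqslant N$. So the inequality is strict.

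Let $s^{(n_0)}$ be the lowest non-zero component of $s$. Its inverse is an element of $V$ times an atom $\alpha'$ with $G(\alpha')\leqslant N$ and $|\alpha'|<\omega^\sigma$. The words $w'_j$ also have weight less than $\omega^\sigma$. Each component of $s^{-1}$ is a finite signed sum of products of $(s^{(n_0)})^{-1}$ and the $s^{(n)}$. As $|w|=\omega^\sigma$, the claim follows.
\end{proof}

\begin{proposition}\label{prop:tor}
We have $\Tor_1^{\Q H}(\D_H,\D_H)=0$. Consequently, if $W$ and $W'$ are $\D_H$-spaces, then $\Ext^1_{\Q H}(W,W')=0$ and $H_1(H;W\otimes W')=0$.
\end{proposition}

\begin{proof}
We show by induction on $\|\bw\|$ that $\Tor_1^{\Q H}(\D,\Q[H]\bw)\to\Tor_1^{\Q H}(\D,\D_H)$ is zero for all $H\geqslant G(\bw)$. The first assertion then follows by taking a direct limit, and the others are formal consequences of it and (D1).

By (D1), $\Q[H]\bw$ is induced from $G(\bw)$. By Shapiro's lemma we may therefore assume that $H=G(\bw)$, and that $H\neq1$. Choose an epimorphism $\phi\colon H\to\Z$ with kernel $N$, and put $S=\D_N[t^{\pm1}]=\D_N\otimes_{\Q N}\Q H$. Since $\D$ is flat over $S$, we have
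\[
\Tor_1^{\Q H}(\D,M)=\D\otimes_S\Tor_1^{\Q N}(\D_N,M),
\]
naturally in $M$. So it suffices to show that $M'\hookrightarrow\D_H$ induces zero on $\Tor_1^{\Q N}(\D_N,-)$ for each finitely generated $N$-submodule $M'\subset\Q[H]\bw$.

Let $W$ be the $\D_N$-span of $M'$. It is finite dimensional, so finitely many of the maps $x\mapsto x^{(n)}t^{-n}$ give an isomorphism $W\cong\D_N^k$. By Lemma \ref{lem:weight}, each of them sends $M'$ into $\Q[N](t^n\bw't^{-n})$ for some $\bw'$ of smaller weight with $G(\bw')\leqslant N$. By induction, each coordinate of $M'\to W$ induces zero on $\Tor_1$, as required.
\end{proof}

\section{Null subgroups and admissible trees}\label{sec:trees}

A cocycle $\delta\colon H\to W$ defines an affine action $h\cdot w=hw+\delta(h)$. A subgroup fixes a point precisely when $\delta$ is a coboundary on it. If $W$ is a $\D_H$-space, we call $W$ with this action an \emph{affine $H$-space}.

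For a non-empty $H$-set $Y$, let $\Delta(Y)$ be the kernel of the augmentation $\Q Y\to\Q$. If $\Delta(Y)$ is torsion-free, then a non-trivial $h\in H$ fixes at most one point of $Y$, because $h-1$ is invertible in $\D_H$. We will use this repeatedly.

\begin{lemma}\label{lem:affine}
If $Y$ embeds equivariantly in an affine $H$-space, then $\Delta(Y)$ is torsion-free.
\end{lemma}

\begin{proof}
Let $W=\D_H\otimes_{\Q H}\Delta(Y)$ and let $\hat W$ be the pushout of $\Q Y\leftarrow\Delta(Y)\to W$. It has an augmentation $\epsilon\colon\hat W\to\Q$ with kernel $W$. By hypothesis, the natural map $Y\to\hat W$, $y\mapsto\bar y$, is injective. We must show that the $\bar y$ are linearly independent over $\Q$.

Let $J\subset\hat W\otimes\hat W$ be the kernel of $\epsilon\otimes\epsilon$. There is an exact sequence $0\to W\otimes\hat W\to J\to W\to0$. By Lemma \ref{lem:tensor}, $W\otimes\hat W$ embeds in a $\D_H$-space $W'$. By Proposition \ref{prop:tor}, this embedding extends to a map $J\to W'$. So $J$ embeds in $W'\oplus W$ and is torsion-free.

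The linear map $y\mapsto\bar y\otimes\bar y$ sends $\Delta(Y)$ into $J$, so it kills the kernel of $\Delta(Y)\to W$. Suppose that $\sum\lambda_i\bar y_i=0$ is a shortest non-trivial relation. It has at least two terms, and $\sum\lambda_i\bar y_i\otimes\bar y_i=0$. Choose a functional $\theta$ with $\theta(\bar y_1)\neq\theta(\bar y_2)$. Then $\sum\lambda_i(\theta(\bar y_i)-\theta(\bar y_1))\bar y_i=0$ is a shorter non-trivial relation, which is a contradiction.
\end{proof}

Recall that $Q\leqslant G$ is \emph{null} if $H_1(Q;\D)\to H_1(G;\D)$ is zero. The term always refers to the fixed group $G$. Subgroups with vanishing first $L^2$-Betti number are null, and in particular cyclic subgroups are. Let $\X$ be the affine $G$-space which corresponds under \eqref{eq:uct} to the identity map of $H_1(G;\D)$. A subgroup is null if and only if it fixes a point of $\X$.

\begin{definition}
A non-empty $H$-set $Y$ is \emph{admissible} if $\Delta(Y)$ is torsion-free and every non-cyclic finitely generated null subgroup of $H$ fixes a point of $Y$. An \emph{admissible $H$-tree} is an $H$-tree with an invariant bipartition $\fA\sqcup\fB$ of its vertices such that $\fB$ is admissible. A cocycle $H\to W$ is \emph{admissible} if it is a coboundary on every non-cyclic finitely generated null subgroup of $H$.
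\end{definition}

All three properties pass to subgroups of $H$. The set $\X$ is admissible by Lemma \ref{lem:affine}. In an admissible tree, the set $\lk(a)\subset\fB$ of neighbours of $a\in\fA$ is an admissible $H_a$-set. We also note that a bipartite graph with $\fB\neq\emptyset$ and no isolated $\fA$-vertices is a tree if and only if
\begin{equation}\label{eq:tree}
\bigoplus_{a\in\fA}\Delta(\lk(a))\to\Delta(\fB)
\end{equation}
is an isomorphism, since the kernel and cokernel are the reduced homology groups of the graph.

In the next two lemmas, $A\leqslant H$, $W_A$ is a $\D_A$-space, and $W=\Ind_A^HW_A=\bigoplus_{a\in H/A}W_a$. By (D1), $W$ embeds in $\D_H\otimes_{\D_A}W_A$.

\begin{lemma}\label{lem:descend}
If a cocycle $\delta\colon H\to W$ is admissible as a cocycle with values in $\D_H\otimes_{\D_A}W_A$, then it is admissible.
\end{lemma}

\begin{proof}
Let $Q$ be non-cyclic, finitely generated and null. Choosing a basis, we may assume that $W_A=\D_A$. Then $\delta|_Q$ is the coboundary of some $p\in\D_H\subset\ser{H}$, and $p\in\Ind_A^H\ser{A}$ by Lemma \ref{lem:support}. Now apply the map induced by a $\D_A$-linear retraction $\ser{A}\to\D_A$.
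\end{proof}

\begin{lemma}\label{lem:build}
Let $\delta\colon H\to W$ be an admissible cocycle with $\delta(A)\subset W_A$. For $a=hA$, put $L_a=\delta(h)+W_a$. Let $T$ be the bipartite graph with $\fA=H/A$, $\fB=\bigcup_aL_a$ and $\lk(a)=L_a$. If $T$ is connected, then it is an admissible $H$-tree.
\end{lemma}

\begin{proof}
The affine action on $W$ satisfies $h\cdot L_a=L_{ha}$, so $H$ acts on $T$. Along an embedded path or cycle $b_0,a_1,b_1,\dots,a_n,b_n$, the differences $b_i-b_{i-1}$ are non-zero and lie in distinct summands $W_{a_i}$. Hence $T$ is a tree, and the distance between $b,b'\in\fB$ is twice the number of non-zero coordinates of $b-b'$. By Lemma \ref{lem:affine}, $\Delta(\fB)$ is torsion-free.

A non-cyclic finitely generated null subgroup $Q$ fixes some $p\in W$. Since $q\cdot b-p=q(b-p)$, its orbits in $T$ are bounded, and so it fixes a vertex. If this vertex is $a\in\fA$, then $Q$ also fixes the unique point of $L_a$ with the same $a$-coordinate as $p$.
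\end{proof}

\section{Admissible hierarchies}\label{sec:hierarchy}

\begin{definition}
A class $\CC$ of finitely generated subgroups of $G$ is \emph{saturated} if it contains a finitely generated subgroup $H$ whenever one of the following holds:
\begin{enumerate}
\item[(S1)] $H$ is null.
\item[(S2)] A finite index subgroup of $H$ lies in $\CC$.
\item[(S3)] There is an admissible $H$-tree all of whose finitely generated elliptic subgroups lie in $\CC$.
\end{enumerate}
\end{definition}

\subsection{Cyclic covers}

The next result plays the part of the Magnus splitting. We cut a long cyclic cover at two distant levels, and obtain two admissible trees whose $\fB$-stabilisers meet only in null subgroups.

\begin{proposition}\label{prop:cyclic}
Let $\CC$ be saturated, let $H$ be finitely generated and let $\phi\colon H\to\Z$ be an epimorphism. If every finitely generated subgroup of $N=\ker\phi$ lies in $\CC$, then so does $H$.
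\end{proposition}

\begin{proof}
Write $H=\langle t,s_1,\dots,s_r\rangle$ with $\phi(t)=1$ and $s_k\in N$. Put $s_{k,j}=t^js_kt^{-j}$, $J_n=\langle s_{k,j}\mid0\leqslant j\leqslant n\rangle$ and $H_m=\phi^{-1}(m\Z)$.

Let $E=H_1(H;\D_H)$. For $K\leqslant H$, let $E(K)\subset E$ be the image of $H_1(K;\D_K)$, so that $E(hKh^{-1})=hE(K)$. By (D1) and Shapiro's lemma, $H_1(H_m;\D_{H_m})\to E$ is an isomorphism. Let $P\subset E$ be the $\D_H$-span of the $E(Q)$ with $Q\leqslant N$ null. It maps to zero in $H_1(G;\D)$.

Choose $c$ so large that $P$ is spanned by those $E(Q)$ with $Q\leqslant J_c$ null, and that some sufficient set of relations for $H$ consists of words in the $s_{k,j}$ with $0\leqslant j\leqslant c$. Put $A=J_c$ and $U=E(A)$. Since $U$ is finite dimensional over $\D_A\subset\D_N$, we may clear denominators by (D2). This gives a basis of $E/P$ and an integer $i\geqslant1$ such that all coordinates of elements of $U$ lie in $\bigoplus_{0\leqslant j<i}\D_Nt^j$. Put $m=2i$. As $\D_H=\bigoplus_{0\leqslant j<m}\D_{H_m}t^j$, we have
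\begin{equation}\label{eq:transverse}
(\D_{H_m}U+P)\cap(\D_{H_m}t^iU+P)=P.
\end{equation}

Let $J=J_{m+c}$, and let $\tilde H$ be the HNN-extension of $J$ whose stable letter $\tau$ conjugates $A$ to $t^mAt^{-m}$ as $t^m$ does. Sending $\tau$ to $t^m$ gives an epimorphism $\tilde H\to H_m$. The group $H_m$ is generated by $t^m$ and the $s_{k,j}$ with $0\leqslant j<m$. By Shapiro's lemma, the conjugates of our relations by $1,t,\dots,t^{m-1}$ form a sufficient set for these generators. They hold in $J$, and hence in $\tilde H$. Thus $H_1(\tilde H;\D_{H_m})=E$.

The Bass--Serre tree of $\tilde H$ has edge set $\tilde H/A$. Let $e$ be the base edge, and let $Y=Je\sqcup J\tau e$ be the set of edges at the vertex fixed by $J$. By \eqref{eq:tree}, $\Delta(\tilde H/A)=\Ind_J^{\tilde H}\Delta(Y)$. Let $W_J$ be the quotient of $\D_J\otimes_{\Q J}\Delta(Y)$ by the images of $H_1(Q;\D_J)$ under the connecting map, for all null $Q\leqslant J$. The cocycle $h\mapsto he-e$ gives a cocycle on $\tilde H$ with values in $\Ind_J^{H_m}W_J$, and this descends to
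\[
\delta\colon H_m\to\Ind_J^{H_m}W_J.
\]
Its class $E\to\D_{H_m}\otimes_{\D_J}W_J$ is the connecting map for $\tilde H/A$, whose kernel is $\D_{H_m}U$, followed by the quotient map. Since $J$ contains $t^jJ_ct^{-j}$ for $0\leqslant j<m$, the $E(Q)$ with $Q\leqslant J$ null span $P$ over $\D_{H_m}$. So the class of $\delta$ has kernel $\D_{H_m}U+P$.

Let $Q\leqslant H_m$ be null and non-cyclic. Then $Q\cap N$ is a non-trivial normal subgroup with $E(Q\cap N)\subset P$. It has a unique fixed point in the affine space $\D_{H_m}\otimes_{\D_J}W_J$, and $Q$ must fix this point. So $\delta$ is admissible by Lemma \ref{lem:descend}. We have $\delta(J)\subset W_J$ and $\delta(t^m)\in W_J$, and $H_m=\langle J,t^m\rangle$. Hence the graph of Lemma \ref{lem:build} is connected and is an admissible $H_m$-tree $T_1$. Its $\fA$-stabilisers lie in $N$, and a subgroup $K$ fixing a $\fB$-vertex has $E(K)\subset\D_{H_m}U+P$.

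Let $T_2$ be the same tree with $h$ acting as $t^{-i}ht^i$. By \eqref{eq:transverse}, a subgroup fixing a $\fB$-vertex in both trees is null. If $K$ is finitely generated and fixes a $\fB$-vertex of $T_1$, then its elliptic subgroups in $T_2$ are null or lie in $N$, so $K\in\CC$ by (S1) and (S3). Applying (S3) to $T_1$ gives $H_m\in\CC$, and so $H\in\CC$ by (S2).
\end{proof}

\subsection{Termination of the hierarchy}

Proposition \ref{prop:cyclic} and Lemma \ref{lem:weight} suggest passing repeatedly to kernels of maps to $\Z$. The difficulty is that these maps may all vanish on the subgroup $G(\bw)$ over which a cocycle is written. In that case we will find an admissible tree directly.

\begin{theorem}\label{thm:hierarchy}
Every saturated class contains all finitely generated subgroups of $G$.
\end{theorem}

\begin{proof}
Let $\CC$ be the smallest saturated class; it is invariant under conjugation. Call a finitely generated subgroup \emph{wild} if it is not in $\CC$, and suppose that wild subgroups exist. By (S3) and Proposition \ref{prop:cyclic}:
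\begin{enumerate}
\item[$(*)$] If $H$ is wild, then every admissible $H$-tree has a wild elliptic subgroup, and every homomorphism $H\to\Z$ has a wild subgroup in its kernel.
\end{enumerate}
Choose a wild subgroup whose first homology has an image of least dimension in $H_1(G;\D)$. This image is non-zero by (S1), and all wild subgroups of the chosen one have the same image. By \eqref{eq:uct}, there is a cocycle $\delta\colon G\to\D$ which is not a coboundary on any of them. For $H\leqslant G$, define an admissible cocycle
\[
\delta_H\colon H\to\ser{H},\qquad\delta_H(h)=\delta(h)|_H.
\]
Call a finitely generated subgroup $H$ \emph{bad} if it has a wild subgroup $H^*$ such that $\delta_H$ is not a coboundary on any wild subgroup of $H^*$. Then $G$ is bad.

\medskip
\noindent\textbf{Step 1.} \emph{Statement $(*)$ holds with `bad' in place of `wild'.}

Let $H$ be bad and let $H^*$ be as above. By $(*)$ for $H^*$, it suffices to show that every wild $H'\leqslant H^*$ has a bad $H$-conjugate. Choose a wild $H''\leqslant H'$ whose first homology has an image of least dimension in $H_1(H';\D_{H'})$. The class of $\delta_H|_{H'}$ is a linear map $H_1(H';\D_{H'})\to\ser{H}$ which is non-zero on this image. It remains so after restricting series to a suitable coset $H'g$ with $g\in H$. Thus $h\mapsto\delta(h)|_{H'g}$ is not a coboundary on any wild subgroup of $H''$. The cocycle $k\mapsto g^{-1}\delta(gkg^{-1})$ is cohomologous to $\delta$, so $g^{-1}H'g$ is bad.

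\medskip
\noindent\textbf{Step 2.} \emph{Let $H$ be bad and let $K\leqslant G$. Suppose that each $\delta_H(h)$ is supported on finitely many left cosets of $K$. Then there is a finite set $F\subset H$ with the following property: if $V\geqslant K$ contains a bad subgroup of $H$, then so does $\langle K,V\cap F\rangle$.}

Let $C=H\cap K$. Then $\delta_H$ takes values in $M=\Ind_C^H\ser{C}\subset\ser{H}$, and by Lemma \ref{lem:support} it is admissible as a cocycle with values in $M$. The module $M$ is the direct limit of the torsion-free modules $M(C_0)=\Ind_{C_0}^H\ser{C}$, where $C_0\leqslant C$ is finitely generated.

Choose generators and a sufficient set of relations for $H$. Choose also finitely many non-cyclic finitely generated null subgroups whose first homology spans that of all null subgroups in $H_1(H;\D_H)$. Lift to $M(C_0)$ the values of $\delta_H$ on the generators, and a fixed point for each of the chosen subgroups. If $C_0$ is large enough, the finitely many equations which express the relations and the fixed points still hold. We obtain a cocycle $\tilde\delta\colon H\to M(C_0)$ lifting $\delta_H$, and it is admissible by Lemma \ref{lem:descend}.

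Let $B$ be a ball about $1$ in the Cayley graph of $H$ which contains generators of $C_0$ and satisfies $\tilde\delta(s)\in\sum_{b\in B}b\otimes\ser{C}$ for each generator $s$ of $H$. We show that $F=B^2$ has the required property.

Given $V$, put $V'=V\cap H$, $A=\langle V\cap F\rangle$ and $K'=\langle K,A\rangle$. Then $C_0\leqslant A\leqslant V'$ and $C\leqslant V'$. Let $W_A=\D_A\otimes_{\D_{C_0}}\ser{C}$ and $W=\Ind_A^{V'}W_A$. Let $\pi\colon M(C_0)\to W$ be the $V'$-linear map sending $h\otimes z$ to $h\otimes(1\otimes z)$ if $h\in V'$, and to zero otherwise. Put $f=\pi\tilde\delta\colon H\to W$. Its restriction to $V'$ is an admissible cocycle.

Along an edge $(h,hs)$ of the Cayley graph, the increment of $f$ is
\[
\pi(h\tilde\delta(s))\in\sum_{v\in hB\cap V'}vW_A.
\]
By the definition of $A$, the set $hB\cap V'$ lies in a single left coset of $A$. If $h\in AB$, this coset is $A$. The set $AB$ spans a connected subgraph, because $aB$ meets $B$ for every $a\in V\cap F$. Hence $f(AB)\subset W_A$. It follows that $f(A)\subset W_A$, and that an edge with non-zero increment has both of its ends mapped into one of the sets $L_{vA}=f(v)+vW_A$. Following paths in the Cayley graph, we see that the graph of Lemma \ref{lem:build} for $f|_{V'}$ is connected. So it is an admissible $V'$-tree.

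By Step 1, some bad subgroup $H'\leqslant V'$ fixes a vertex of this tree. Multiplication defines a $V'$-linear map $\mu\colon W\to\ser{V'}$ such that $\mu(vW_A)\subset\ser{vK'}$ and $\delta_{H'}(h)=\mu f(h)|_{H'}$ for $h\in H'$. As $\delta_{H'}$ is not a coboundary, $H'$ does not fix a $\fB$-vertex. So it fixes some $vA\in\fA$. Then $f|_{H'}$ is cohomologous to a cocycle with values in $vW_A$, and so $\delta_{H'}$ is cohomologous to a cocycle supported on $vK'\cap H'$. This set must be non-empty, so $v\in H'K'$. Since $H'\leqslant vK'v^{-1}$, we conclude that $H'\leqslant K'$.

\medskip
\noindent\textbf{Step 3.} Say that a list $\bw$ \emph{carries} $H$ if each $\supp\delta_H(h)$ is covered by finitely many left translates of the sets $\supp w$, with $w\in\bw$. This can be checked on generators of $H$, and it passes to subgroups. Some list carries $G$. Choose a bad subgroup $H$ and a list $\bw$ carrying it, with $\|\bw\|$ as small as possible.

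Let $K=G(\bw)$ and let $F$ be given by Step 2. Among the finitely generated subgroups $V\geqslant K$ which contain a bad subgroup of $H$, choose one with $V\cap F$ minimal. By Step 2, we may assume that $V=\langle K,V\cap F\rangle$. Bad subgroups are non-trivial, so $\phi=\phi_V$ is defined; let $N$ be its kernel. By Step 1, there is a bad subgroup $H'\leqslant H\cap N$.

If $K\leqslant N$, then $\langle K,H'\rangle\leqslant N$ omits an element of $V\cap F$, contrary to the choice of $V$. So $\phi$ is non-zero on $K$. A translate $g\supp w$ which meets $N$ has $g\in V$, and by \eqref{eq:level} it meets $N$ in $g\supp w^{(-\phi(g))}$. Only finitely many such components are needed for the generators of $H'$. By Lemma \ref{lem:weight}, $H'$ is carried by a list of smaller weight than $\bw$. This contradiction completes the proof.
\end{proof}

\section{Finiteness of admissible splittings}\label{sec:finite}

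The trees constructed so far need not be cocompact, and we have no control over their stabilisers. We first deal with the $\fA$-vertices.

\begin{lemma}\label{lem:refine}
Let $H$ be finitely generated, let $T$ be an admissible $H$-tree and let $\fB_1\subset\fB$ be finite. There is a cocompact bipartite $H$-tree $T'$, with vertex classes $\fA'$ and $\fB'$, such that $\fB'$ is a non-empty $H$-subset of $\fB$ containing $\fB_1$, and the stabilisers of the vertices in $\fA'$ are finitely generated and elliptic in $T$.
\end{lemma}

\begin{proof}
Let $T_0\subset T$ be a cocompact invariant subtree which meets $\fB$ and contains $\fB_1$, and put $\fB'=\fB\cap T_0$. The $H$-module $\Delta(\fB')$ is finitely generated. Let $a\in\fA\cap T_0$ and let $L$ be its link in $T_0$. By \eqref{eq:tree}, $\Delta(L)$ is a finitely generated $H_a$-module.

Let $y_1,\dots,y_k$ represent the $H_a$-orbits in $L$. Choose a finitely generated $A_0\leqslant H_a$ such that $\Delta(\bigcup A_0y_i)$ generates $\Delta(L)$. Let $A_\infty$ be generated by $A_0$ and the $H_a$-stabilisers of the $y_i$. The $H_a$-translates of $\bigcup A_\infty y_i$ partition $L$, and differences of points in the same translate span $\Delta(L)$. So there is just one translate, and $A_\infty=H_a$.

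Write $H_a=\bigcup A_n$, where $A_{n+1}$ is generated by $A_n$ and an element $g$ fixing some $y_i$. Put $L_n=\bigcup_jA_ny_j$ and $M_n=\Ind_{A_n}^{H_a}\Delta(L_n)$. Since $(g-1)y_j=(g-1)(y_j-y_i)$, the maps $M_n\to M_{n+1}$ are surjective, and their direct limit is $\Delta(L)$. The dimensions of the spaces $\D\otimes_{\Q H_a}M_n$ are finite, so they stabilise. As $M_n$ is torsion-free, $M_n\to\Delta(L)$ is an isomorphism for large $n$.

Now replace $a$ by the set $H_a/A_n$, joining $hA_n$ to the points of $hL_n$. Do this equivariantly for every orbit of $\fA$-vertices. The result is a tree by \eqref{eq:tree}.
\end{proof}

\begin{proposition}\label{prop:finite}
Let $H$ be finitely generated.
\begin{enumerate}
\item[(a)] $H_1(H;Z\otimes\Delta(Y))=0$ for every admissible $H$-set $Y$ and every torsion-free $H$-module $Z$.
\item[(b)] In every admissible $H$-set, the stabilisers are finitely generated, and only finitely many orbits have non-cyclic stabilisers.
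\item[(c)] The images of $H_2(Q;\Q)$, for $Q\leqslant H$ null, span a subspace of finite codimension in $H_2(H;\Q)$.
\end{enumerate}
\end{proposition}

Taking $Z=\D_H$ in (a) shows that, for any admissible $H$-set $Y$, the map
\begin{equation}\label{eq:independent}
\bigoplus_{y\in H\backslash Y}H_1(H_y;\D)\to H_1(H;\D)\quad\text{is injective.}
\end{equation}

\begin{proof}
By Theorem \ref{thm:hierarchy}, it suffices to show that the subgroups satisfying (a), (b) and (c) form a saturated class.

If $H$ is cyclic, then (a) holds because a non-trivial element fixes no non-zero vector in a torsion-free module, and (b) and (c) are clear. If $H$ is null and non-cyclic, then it fixes one point of $Y$ and acts freely on the rest. So $\Delta(Y)$ is free and all three statements hold. This gives (S1). For (S2), recall that the homology of a finite index subgroup surjects onto that of $H$ for any $\Q H$-module, and that torsion-free virtually cyclic groups are cyclic.

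Now let $T$ be an admissible $H$-tree whose finitely generated elliptic subgroups satisfy (a), (b) and (c). By taking direct limits, (a) holds for all vertex stabilisers.

\medskip
\noindent\textbf{Proof of (a).} Let $\X_H\subset\X$ be the set of points $x$ for which $H_x$ is not locally cyclic. Each such $H_x$ has a unique fixed point in any admissible $H$-set. This gives an equivariant map $\X_H\to\fB$. Adding free orbits to $\X_H$, we obtain an admissible $H$-set $X'$ with an equivariant surjection onto $\fB$. The fibre $X'_b$ over $b$ is an admissible $H_b$-set. By \eqref{eq:tree}, there is an exact sequence
\[
0\to\bigoplus_{b\in\fB}\Delta(X'_b)\to\Delta(X')\to\bigoplus_{a\in\fA}\Delta(\lk(a))\to0.
\]
By Shapiro's lemma, $H_1(H;M\otimes\Delta(X'))=0$ for every torsion-free $M$, and hence whenever $M$ is an extension of one torsion-free module by another. For such $M$, it follows that $H_2(H;M)$ is spanned by the images of $H_2(H_x;M)$ with $x\in\X_H$.

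Given $Y$ and $Z$, choose embeddings $Z\subset Z^+$ and $\Delta(Y)\subset W$ in $\D_H$-spaces. Put
\[
M=(Z^+\otimes W)/(Z\otimes\Delta(Y)).
\]
It has the submodule $Z\otimes(W/\Delta(Y))$, with quotient $(Z^+/Z)\otimes W$. Both are torsion-free by Lemma \ref{lem:tensor}. By Proposition \ref{prop:tor}, the connecting map $H_2(H;M)\to H_1(H;Z\otimes\Delta(Y))$ is surjective. On $H_2(H_x;M)$ it factors through $H_1(H_x;Z\otimes\Delta(Y))$, which vanishes because $\Delta(Y)$ is a free $H_x$-module. This proves (a), and hence \eqref{eq:independent}, for $H$.

\medskip
\noindent\textbf{Proof of (c).} Let $T'$ be given by Lemma \ref{lem:refine}. Its edge stabilisers are finitely generated, by (b) for the stabilisers of vertices in $\fA'$ acting on $\fB$. As $H$ is finitely generated, so are all vertex stabilisers of $T'$. Now (c) follows from the Mayer--Vietoris sequence of $T'$.

\medskip
\noindent\textbf{Proof of (b).} Let $Y$ be an admissible $H$-set. We first claim that, for $a\in\fA'$ and $y\in Y$, the group $A=H_a$ has only finitely many non-free orbits on $Ay\times\lk(a)$.

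By (b) for $A$, there are admissible $A$-subsets $Y_1\subset Y$ and $Y_2\subset\fB$ which have finitely many orbits and contain $Ay$ and $\lk(a)$ respectively. By (b) again, $H_1(A;\Q Y_i)$ is finite dimensional. By (c), the map $H_2(A;\Q Y_2)\to H_2(A;\Q)$ has finite dimensional cokernel. Hence $H_1(A;\Delta(Y_2))$ is finite dimensional. By (a), $H_1(A;\Q Y_1\otimes\Delta(Y_2))$ injects into it. It follows that $H_1(A;\Q[Y_1\times Y_2])$ is finite dimensional. The stabilisers in $Y_1\times Y_2$ are finitely generated, by two applications of (b). By local indicability, each non-free orbit contributes at least one to this dimension. This proves the claim.

Consider the action of $H$ on the forest $T'\times Y$. By (b) for the vertex groups of $T'$, its vertex stabilisers are finitely generated, and only finitely many orbits of vertices have non-cyclic stabilisers. Let $\Phi$ be the forest obtained by deleting the open edges with trivial stabiliser. If a vertex $(a,y)$ with $a\in\fA'$ has cyclic stabiliser, then it meets at most one edge of $\Phi$, since fixed points in $\fB$ are unique. By the claim, only finitely many orbits of edges remain in $\Phi$ once these leaves are pruned. Thus the stabilisers of the components of $\Phi$ are finitely generated, and they are cyclic for all but finitely many orbits of components.

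Collapsing the components of $\Phi$ gives an action of each $H_y$ on a tree with trivial edge stabilisers. So each $H_y$ is the free product of a finitely generated group and a free group, and $H_y$ is free for all but finitely many orbits. By \eqref{eq:independent}, $\sum_{y\in H\backslash Y}\bt(H_y)$ is finite. Hence these free groups have finite rank, and only finitely many of them are non-cyclic.
\end{proof}

\section{Relative hyperbolicity}\label{sec:combination}

For finitely generated $H$, let $\PP(H)$ be the family of non-cyclic stabilisers $H_x$ with $x\in\X$. By Proposition \ref{prop:finite}(b), it consists of finitely many conjugacy classes of finitely generated subgroups. Relative hyperbolicity and relative quasi-convexity in $H$ refer to $\PP(H)$ unless another family is named.

We use the following facts about a finitely generated torsion-free group $H$. All families consist of finitely many conjugacy classes of finitely generated subgroups.
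\begin{enumerate}
\item[(R1)] $H$ is hyperbolic relative to a family if and only if it acts cocompactly, with trivial edge stabilisers, on a connected fine hyperbolic graph whose non-trivial vertex stabilisers form that family \cite{Bow12}. A subgroup is relatively quasi-convex if and only if it acts cocompactly on a non-empty connected quasi-isometrically embedded subgraph \cite{MW11}.
\item[(R2)] If $H$ is hyperbolic relative to subgroups which are themselves relatively hyperbolic, then it is hyperbolic relative to their peripheral subgroups \cite[Corollary 1.14]{DS05}.
\item[(R3)] Suppose that $H$ is hyperbolic relative to $\PP$, and that each member of $\PP$ lies in a member of $\mathcal E$. Then $H$ is hyperbolic relative to $\mathcal E$ if and only if $\mathcal E$ is a malnormal family of $\PP$-quasi-convex subgroups. In that case, a subgroup is $\PP$-quasi-convex if and only if it is $\mathcal E$-quasi-convex and meets each member of $\mathcal E$ in a $\PP$-quasi-convex subgroup \cite[Theorems 1.1 and 1.3]{Yan14}.
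\end{enumerate}
We also use the transitivity of relative quasi-convexity and the invariance of both notions under commensurability \cite{DS05,Hru10}.

Given an admissible $H$-tree $T$, apply Lemma \ref{lem:refine} with $\fB_1$ meeting every orbit in $\fB$ that has non-cyclic stabilisers. This is possible by Proposition \ref{prop:finite}(b). The resulting tree is admissible and cocompact, and its vertex and edge stabilisers are finitely generated and elliptic in $T$. We call an admissible tree \emph{of finite type} if it is cocompact with finitely generated stabilisers. Thus, to verify (S3), it suffices to consider trees of finite type.

\begin{lemma}\label{lem:combination}
Let $T$ be an admissible $H$-tree of finite type. Suppose that each vertex group $H_v$ is relatively hyperbolic, and that each edge group is relatively quasi-convex in the adjacent $\fA$-vertex group. Then $H$ is relatively hyperbolic. A finitely generated subgroup $K\leqslant H$ is relatively quasi-convex provided that $K\cap H_v$ is relatively quasi-convex in $H_v$ for every $v$.
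\end{lemma}

\begin{proof}
Let $a\in\fA$. As $\lk(a)$ is admissible, the edge groups at $a$ form a malnormal family in $H_a$, and each member of $\PP(H_a)$ lies in one of them. By (R3), $H_a$ is hyperbolic relative to these edge groups. Let $\Gamma_a$ be the coned-off Cayley graph with one cone vertex for each point of $\lk(a)$. It is fine and hyperbolic.

Glue the graphs $\Gamma_a$ equivariantly along their cone vertices, in the pattern of $T$. In the resulting graph $\Gamma$, every embedded circuit lies in a single $\Gamma_a$. So $\Gamma$ is fine and hyperbolic, and by (R1) $H$ is hyperbolic relative to the groups $H_b$ with $b\in\fB$. Admissibility gives $\PP(H)=\bigcup_b\PP(H_b)$, so $H$ is relatively hyperbolic by (R2).

Let $\Lambda_0\subset\Gamma$ be a non-empty connected $K$-cocompact subgraph. Only finitely many $K$-orbits of the graphs $\Gamma_a$ contain an edge of $\Lambda_0$. For each such $a$, (R3) and (R1) let us enlarge $\Lambda_0\cap\Gamma_a$ to a connected, $(K\cap H_a)$-cocompact, quasi-isometrically embedded subgraph of $\Gamma_a$. Doing so equivariantly gives a connected $K$-cocompact subgraph $\Lambda\subset\Gamma$. A geodesic between vertices of $\Lambda$ passes from one $\Gamma_a$ to the next at cut vertices, and these lie in $\Lambda$. Hence $\Lambda$ is quasi-isometrically embedded, and $K$ is quasi-convex relative to the groups $H_b$. Now apply (R3).
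\end{proof}

\begin{proposition}\label{prop:relhyp}
Every finitely generated $H\leqslant G$ is hyperbolic relative to $\PP(H)$, and the stabilisers in any admissible $H$-set are relatively quasi-convex.
\end{proposition}

\begin{proof}
We check that the subgroups with these two properties form a saturated class. A null subgroup $H$ is cyclic or has $\PP(H)=\{H\}$, which gives (S1). If $H_0\leqslant H$ has finite index, then $\PP(H_0)=\{P\cap H_0\mid P\in\PP(H)\}$, which gives (S2).

For (S3), take a tree of finite type. Its links are admissible, so Lemma \ref{lem:combination} applies and $H$ is relatively hyperbolic. If $Y$ is an admissible $H$-set and $y\in Y$, then $H_y$ is finitely generated by Proposition \ref{prop:finite}(b), and $H_y\cap H_v$ is a stabiliser in the admissible $H_v$-set $Y$. So $H_y$ is relatively quasi-convex by the same lemma.
\end{proof}

\section{Main results and further questions}\label{sec:main}

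\begin{theorem}\label{thm:relative}
Let $G$ be a finitely generated locally indicable group. The maximal non-cyclic subgroups of $G$ with vanishing first $L^2$-Betti number are finitely generated and fall into finitely many conjugacy classes, and $G$ is hyperbolic relative to them.
\end{theorem}

\begin{proof}
Let $x\in\X$. The map $H_1(G_x;\D)\to H_1(G;\D)$ is zero because $G_x$ is null, and it is injective by \eqref{eq:independent}. Hence $\bt(G_x)=0$. Conversely, a non-trivial subgroup with vanishing first $L^2$-Betti number is null, and so lies in a unique $G_x$. The family in the statement is therefore $\PP(G)$, and the result follows from Propositions \ref{prop:finite} and \ref{prop:relhyp}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated locally indicable group. The following are equivalent:
\begin{enumerate}
\item $\bt(H)>0$ for every non-cyclic finitely generated subgroup $H\leqslant G$.
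\item $G$ is hyperbolic, locally quasi-convex and virtually special.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). By Theorem \ref{thm:relative}, $\PP(G)$ is empty, so every null subgroup is cyclic. By Proposition \ref{prop:relhyp}, every finitely generated subgroup is hyperbolic. We show that those which are locally quasi-convex and virtually special form a saturated class. Conditions (S1) and (S2) are clear.

Let $T$ be an admissible $H$-tree of finite type whose vertex groups lie in the class, and let $K\leqslant H$ be finitely generated. For $b\in\fB$, the group $K\cap H_b$ is finitely generated by Proposition \ref{prop:finite}(b). If $e$ is an edge at $b$, then $K\cap H_e=(K\cap H_b)\cap H_e$ is an intersection of two quasi-convex subgroups of $H_b$, and so it is finitely generated. Thus $K$ acts on $T$ with finitely generated edge stabilisers, and hence with finitely generated vertex stabilisers. These are quasi-convex in the vertex groups of $H$. By Lemma \ref{lem:combination}, $K$ is quasi-convex in $H$.

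In particular, the edge groups of $T$ are quasi-convex in $H$. By Wise's theorem \cite[Theorems 13.1 and 13.3]{Wis21}, a hyperbolic group which splits as a finite graph of virtually special groups with quasi-convex edge groups is virtually special. This proves (S3), and (2) follows from Theorem \ref{thm:hierarchy}.

Now assume (2), and let $H\neq1$ be finitely generated with $\bt(H)=0$. Then $H$ is virtually RFRS \cite{Ago08}. By Kielak's theorem \cite{Kie20}, a finite index subgroup of $H$ maps onto $\Z$ with finitely generated kernel. This kernel is a quasi-convex normal subgroup of infinite index in a torsion-free hyperbolic group, so it is trivial. Hence $H$ is cyclic.
\end{proof}

\begin{corollary}\label{cor:complexes}
The fundamental group of a finite connected two-complex with negative immersions is hyperbolic, locally quasi-convex and virtually special.
\end{corollary}

\begin{proof}
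Let $X$ be the complex, let $1\neq H\leqslant\pi_1(X)$ be finitely generated, and let $F\to H$ be an epimorphism from a finitely generated free group. Given finitely many relations of $H$, attach van Kampen diagrams for them to a subdivided rose representing $F$, and fold the resulting map to $X$, as in \cite{LW22}. This gives an immersion $Y\to X$ of a finite connected complex, together with epimorphisms $F\to\pi_1(Y)\to H$ such that the given relations hold in $\pi_1(Y)$.

We may choose the relations so that $H_1(Y;\Q)=H_1(H;\Q)$. Since $\chi(Y)<0$ or $\pi_1(Y)$ is free and non-trivial, this space is non-zero. So $\pi_1(X)$ is locally indicable.

If $H$ is non-cyclic, choose a sufficient set of relations, so that $\bt(H)=\dim H_1(Y;\D_H)$. If $\chi(Y)<0$, this is at least $-\chi(Y)>0$. Otherwise $\pi_1(Y)$ is free of rank $r\geqslant2$, and it equals $r-1>0$. Now apply Theorem \ref{thm:main}.
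\end{proof}

\begin{corollary}\label{cor:properties}
A group satisfying the conditions of Theorem \ref{thm:main} is coherent, linear over $\Z$, virtually free-by-cyclic and of cohomological dimension at most two.
\end{corollary}

\begin{proof}
Quasi-convex subgroups of hyperbolic groups are finitely presented, and virtually special groups are linear over $\Z$. A virtually special, locally quasi-convex hyperbolic group is virtually free-by-cyclic \cite[Theorem A.2]{FLS26}. As the group is torsion-free, the last assertion follows from Serre's theorem.
\end{proof}

Theorem \ref{thm:relative} is a relative version of the hyperbolicity in Theorem \ref{thm:main}. We have not proved a relative version of virtual specialness. The obstacle is that an edge group of an admissible tree may meet a peripheral subgroup in a distorted subgroup.

\begin{question}
Let $G$ be a locally indicable hyperbolic group such that every member of $\PP(G)$ is virtually special. Is $G$ virtually special?
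\end{question}

Condition (1) of Theorem \ref{thm:main} makes sense for any group, whereas our hierarchy needs maps to $\Z$.

\begin{question}
Does Theorem \ref{thm:main} hold for all finitely generated torsion-free groups?
\end{question}

\begin{thebibliography}{OAI26b}

\bibitem[Ago08]{Ago08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[Bow12]{Bow12} B.~H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem[BS78]{BS78} R.~Bieri and R.~Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978), 258--278.

\bibitem[DHS04]{DHS04} W.~Dicks, D.~Herbera and J.~S\'anchez, \emph{On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra \textbf{32} (2004), 1127--1149.

\bibitem[DS05]{DS05} C.~Dru\c{t}u and M.~Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology \textbf{44} (2005), 959--1058.

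\bibitem[FLS26]{FLS26} S.~P. Fisher, M.~Linton and P.~S\'anchez-Peralta, \emph{Coherent RFRS groups}, arXiv:2603.16763.

\bibitem[Gr\"a20]{Gra20} J.~Gr\"ater, \emph{Free division rings of fractions of crossed products of groups with Conradian left-orders}, Forum Math. \textbf{32} (2020), 739--772.

\bibitem[How81]{How81} J.~Howie, \emph{On pairs of $2$-complexes and systems of equations over groups}, J. Reine Angew. Math. \textbf{324} (1981), 165--174.

\bibitem[Hru10]{Hru10} G.~C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010), 1807--1856.

\bibitem[Jai24]{Jai24} A.~Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, arXiv:2403.09515.

\bibitem[JKS26]{JKS26} A.~Jaikin-Zapirain, M.~Kudlinska and P.~S\'anchez-Peralta, \emph{Thurston norm, polytopes and splitting complexity}, arXiv:2606.31774.

\bibitem[JL20]{JL20} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020), 1741--1793.

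\bibitem[JL25]{JL25} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) \textbf{201} (2025), 909--959.

\bibitem[Kie20]{Kie20} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem[KM26]{KM26} O.~Kharlampovich and A.~Miasnikov, \emph{Relative hyperbolicity of one-relator groups, and their Baumslag--Solitar subgroups}, arXiv:2612.24512.

\bibitem[Lin22]{Lin22} M.~Linton, \emph{One-relator hierarchies}, arXiv:2202.11324.

\bibitem[LW22]{LW22} L.~Louder and H.~Wilton, \emph{Negative immersions for one-relator groups}, Duke Math. J. \textbf{171} (2022), 547--594.

\bibitem[MW11]{MW11} E.~Mart\'inez-Pedroza and D.~T. Wise, \emph{Relative quasiconvexity using fine hyperbolic graphs}, Algebr. Geom. Topol. \textbf{11} (2011), 477--501.

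\bibitem[OAI26a]{OAIa} OpenAI, \emph{Baumslag--Solitar-free one-relator groups are hyperbolic}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[OAI26b]{OAIb} OpenAI, \emph{Virtual compact specialness of hyperbolic one-relator groups}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem[Pro26]{Pro26} \emph{Pronilpotent completions of groups and concordance theory}, arXiv:2612.34007.

\bibitem[PT11]{PT11} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\bibitem[Wis04]{Wis04} D.~T. Wise, \emph{Sectional curvature, compact cores, and local quasiconvexity}, Geom. Funct. Anal. \textbf{14} (2004), 433--468.

\bibitem[Wis21]{Wis21} D.~T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Annals of Mathematics Studies, vol. 209, Princeton University Press, 2021.

\bibitem[Yan14]{Yan14} W.~Yang, \emph{Peripheral structures of relatively hyperbolic groups}, J. Reine Angew. Math. \textbf{689} (2014), 101--135.

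\end{thebibliography}

\end{document}
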